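\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\def\e{\epsilon}
\def\p{\partial}
\def\la{\langle}
\def\ra{\rangle}
\def\D{\mathbb{D}}
\def\C{\mathbb{C}}
\def\ddb{\sqrt{-1}\partial\bar\partial}
\def\zz{\partial_z\partial_{\bar z}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\av}{av}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}
\title[Rational curves and the K\"ahler-Ricci flow]
{Rational curves and the existence time of the K\"ahler-Ricci flow
on complete manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 53E30; Secondary 32Q15, 32U05, 14E30}

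\begin{abstract}
In \cite{CTY}, Chau, Tam and Yu used pseudolocality to prove long time
existence for the K\"ahler-Ricci flow on a complete non-compact manifold
whose bisectional curvature is non-negative and decays at infinity, and
whose injectivity radius is positive. In this article we determine the
existence time for every complete K\"ahler metric of bounded curvature.
It is the first time at which an almost closed holomorphic disc loses
its area. If the injectivity radius is positive, the singular set is the
union of the rational curves whose area tends to zero, and every finite
time singularity produces such a curve, in the manifold or in a limit at
infinity. In particular, the flow of any complete K\"ahler metric of
bounded geometry on $\C^n$ exists for all time. The main step is a
pointwise pseudolocality estimate which holds up to the sharp time.
\end{abstract}

\maketitle

\section{Introduction}

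This article concerns the K\"ahler-Ricci flow
\begin{equation}\label{KRF}
\frac{\p}{\p t}\omega=-\Ric(\omega),\qquad \omega(0)=\omega_0,
\end{equation}
where $(M,\omega_0)$ is a connected complete K\"ahler manifold of complex
dimension $n$ with bounded curvature. By \cite{Sh1,Sh2,CZ} there is a
unique maximal solution on $M\times[0,T)$ whose curvature is bounded on
$M\times[0,T']$ for each $T'<T$. If $T<\infty$, the curvature is unbounded
on $M\times[0,T)$. We write
$$\theta_t=\omega_0-t\Ric(\omega_0),$$
so the area of a compact curve at time $t$ is the integral of $\theta_t$.

When $M$ is compact, $T$ is the first time at which the class of
$\theta_t$ is not K\"ahler \cite{TZ}, and the singularities form along the
null locus of this class \cite{CT}. If $T<\infty$, then by the cone theorem
some rational curve loses its area at time $T$. This is due to Mori
\cite{Mo} for projective manifolds, and follows from \cite{CH,HP,Ou} for
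compact K\"ahler manifolds.

When $M$ is non-compact, Lott and Zhang \cite{LZ} characterized $T$ by the
existence of a function $\psi$, bounded together with its derivatives, for
which $\theta_t+\ddb\psi$ is uniformly positive. The problem is to decide
from the geometry of $M$ when such a function exists. For non-negative
bisectional curvature, long time existence was proved under decay
conditions by Shi \cite{Sh2}, Ni-Tam \cite{NT} and Chau-Tam-Yu \cite{CTY}.
These works were aimed at Yau's uniformization conjecture. The recent
proof of that conjecture in \cite{O1} constructs an immortal solution, with
no curvature bound, when the bisectional curvature is positive.

Our aim is to show that Mori's description of the existence time holds on
non-compact manifolds, with no condition on the sign or the decay of the
curvature. By a {\it disc} we mean a holomorphic map to $M$ defined near
the closure of the unit disc $\D$. By a {\it rational curve} we mean a
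non-constant holomorphic map from $\mathbb P^1$.

\begin{defn}\label{bubble}
Let $S>0$ and $0<\e<1$. An {\it $(S,\e)$-bubble at $x$} is a non-constant
disc $h$ with $h(0)=x$ such that:
\begin{enumerate}
\item[\bf(b1)] $\int_\D h^*\omega_0\le 4\pi nS$;
\item[\bf(b2)] $\int_\D h^*\theta_S\le 0$;
\item[\bf(b3)] $|h'(z)|_{\omega_0}\le \e\int_\D h^*\omega_0$ for
$\e\le|z|\le1$.
\end{enumerate}
\end{defn}

Thus a bubble has bounded area and is almost constant outside a small
neighborhood of the origin. It remains a bubble if $S$ or $\e$ is
increased. The definition involves only the initial metric. We obtain the
following:

\begin{thm}\label{t1}
For every complete K\"ahler metric $\omega_0$ with bounded curvature,
$$T=\inf\{S:\ M\text{ contains an $(S,\e)$-bubble for every }\e\},$$
where $\inf\emptyset=\infty$.
\end{thm}

Suppose next that $\omega_0$ has {\it bounded geometry}, meaning that its
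injectivity radius is also bounded away from zero. Then the bubbles close
up. Given points $x_k\in M$, a subsequence of $(M,\omega(t),x_k)$, $0<t<T$,
converges smoothly to a complete K\"ahler-Ricci flow $(M',\omega'(t),x')$
by \cite{Sh1,CGT,H}. If $x_k$ converges in $M$, the limit is the original
flow. When $T<\infty$, we call a rational curve in $M'$ {\it vanishing} if
its area tends to zero as $t\to T$. The {\it singular set} $\Sigma$ consists
of the points of $M$ having no neighborhood $U$ such that the curvature is
bounded on $U\times[0,T)$.

\begin{thm}\label{t2}
Let $\omega_0$ have bounded geometry and suppose $T<\infty$.
\begin{enumerate}
\item[(i)] If $|Rm|(x_k,t_k)\to\infty$, then every limit $(M',\omega'(t),x')$
of $(M,\omega(t),x_k)$ contains a vanishing rational curve $u$ through $x'$
with $1\le c_1(M')\cdot u\le 2n$.
\item[(ii)] $\Sigma$ is the union of the vanishing rational curves in $M$.
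\end{enumerate}
\end{thm}

This gives topological criteria for long time existence.

\begin{cor}\label{c1}
Let $\omega_0$ have bounded geometry.
\begin{enumerate}
\item[(i)] If $c_1(M)$ or $[\omega_0]$ vanishes on $\pi_2(M)$, then
$T=\infty$. In particular this holds for every complete K\"ahler metric of
bounded geometry on $\C^n$.
\item[(ii)] If $[\omega_0/2\pi]$ is integral, then $T$ is infinite, or is
rational with denominator at most $2n$.
\end{enumerate}
\end{cor}

In the setting of \cite{CTY} there are no curves at infinity.

\begin{cor}\label{c2}
Let $M$ be non-compact, let $\omega_0$ have bounded geometry, and suppose
$|Rm|(x,0)\to0$ as $x\to\infty$. Then
$$T=\inf_u\frac{\int u^*\omega_0}{2\pi\,c_1(M)\cdot u},$$
where $u$ runs over the rational curves in $M$ with $c_1(M)\cdot u>0$. If
$T<\infty$, the infimum is attained and $\Sigma$ is a compact analytic set.
In particular $T=\infty$ if $M$ contains no rational curve.
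\end{cor}

The long time existence theorem of \cite{CTY} follows from this, see Remark
\ref{rCTY}. All these results rest on the next estimate. Like Perelman's
pseudolocality theorem \cite{P}, it says that large curvature which forms
elsewhere does not affect a good point. It assumes a global bound on the
initial curvature, but it needs no volume bound and is not restricted to a
short time.

\begin{thm}\label{t3}
Given $n$, $S>0$ and $0<\e<1$, there is $C=C(n,S,\e)$ with the following
property. Suppose the bisectional curvatures of $\omega_0$ lie in $[-1,1]$.
Let $x\in M$, and let $t\in[0,T)$ satisfy $t\le S-\e$.
\begin{enumerate}
\item[(i)] If there is no $(S,\e)$-bubble at $x$, then
$C^{-1}\omega_0\le\omega(t)\le C\omega_0$ at $x$.
\item[(ii)] If there is no $(S,\e)$-bubble at any point of the initial ball
$B_0(x,\e)$, then $|Rm|(x,t)\le C$.
\end{enumerate}
\end{thm}

To prove Theorem \ref{t3}, we bound the volume form from below by an
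infimum over discs, using Magn\'usson's version \cite{Ma} of the
Poletsky-Rosay disc formula. We then show that this infimum can be very
negative only if there is a bubble. This is a quantitative non-compact form
of the theorem of Miyaoka and Mori \cite{MM}, and we prove it by minimizing
a functional on discs.

Disc functionals were recently applied to rational curves on compact
K\"ahler manifolds by Li-Sun-Wang-Zhou \cite{LSWZ}; see also \cite{O2} for
the related conjecture of Kobayashi. Minimization over discs with a small
area penalty appears in \cite{O1}. We claim no priority for these ideas,
nor for the existence of rational curves when $M$ is compact. To work
without compactness or an injectivity radius bound, we also penalize the
Green energy of the area measure. Its second variation has a favorable
sign, which is an analytic counterpart of the Hodge index argument in
\cite{MM}.

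The article is arranged as follows. In \S2--\S4 the metric is fixed. In \S2
and \S3 we estimate holomorphic discs and their variations, and in \S4 we
prove the Miyaoka-Mori type inequality. In \S5 we relate discs to the volume
form of the flow. In \S6 we prove Theorems \ref{t3} and \ref{t1}, and in
\S7 we prove Theorem \ref{t2} and its corollaries.

\section{A gradient estimate for holomorphic discs}

For a real $(1,1)$-form $\beta=\sqrt{-1}\beta_{i\bar j}dz^i\wedge d\bar z^j$
we write $\beta(v)=\beta_{i\bar j}v^i\bar v^j$. Thus $|v|^2=\omega(v)$, and
$f^*\beta=2\beta(f')\,dm$ for a holomorphic map $f:\D\to M$, where $dm$ is
Lebesgue measure. Integrals with respect to $dm$ are over $\D$ unless
otherwise stated. We write $\D_r=\{|z|<r\}$, and $\av_r$ for the mean over
$\p\D_r$. The Ricci form is $\Ric=-\ddb\log\det g$.

In \S2--\S4, $(M,\omega)$ is a K\"ahler manifold satisfying:
\begin{enumerate}
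\item[\bf(A1)] $\omega$ is complete.
\item[\bf(A2)] $|R(v,\bar v,w,\bar w)|\le|v|^2|w|^2$ for all $(1,0)$-vectors
$v,w$.
\end{enumerate}
Then $|\Ric(v)|\le n|v|^2$. The forms $\theta_S$ and the bubbles are those
of $\omega_0=\omega$. A holomorphic section $s$ of $f^*TM$ satisfies
\begin{equation}\label{bochner}
\zz|s|^2=|\nabla s|^2-R(f',\overline{f'},s,\bar s),
\end{equation}
and hence $\zz\log|s|^2\ge-|f'|^2$ where $s\ne0$.

\begin{lem}\label{grad}
Let $f$ be holomorphic on $B(z,r)\subset\C$, with
$\int_{B(z,r)}f^*\omega\le\frac16$. Then
$|f'(z)|^2\le 2r^{-2}\int_{B(z,r)}f^*\omega$.
\end{lem}
\begin{proof}
By (\ref{bochner}), the area density $E=2|f'|^2$ satisfies
$\Delta E\ge-2E^2$ for the Euclidean Laplacian. A non-negative function
with this property and with $\int_{B(z,r)}E\,dm<\pi/16$ satisfies
$E(z)\le\frac8{\pi r^2}\int_{B(z,r)}E\,dm$, by the mean value inequality
\cite[Lemma 4.3.2]{MS}.
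\end{proof}

For a holomorphic map $f:\D\to M$ of finite area and $0<r\le1$, put
$$a(r)=\int_{\D_r}f^*\omega,\qquad A(f)=a(1).$$
For a bounded real $(1,1)$-form $\beta$, put
\begin{equation}\label{Ndef}
N_r(f,\beta)=\frac2\pi\int_{\D_r}\log\frac r{|z|}\,\beta(f')\,dm
=\frac1\pi\int_0^r\Big(\int_{\D_\tau}f^*\beta\Big)\frac{d\tau}\tau ,
\end{equation}
and $N=N_1$. The normalization is that of Jensen's formula
\begin{equation}\label{jensen}
\av_r\psi-\psi(0)=\frac2\pi\int_{\D_r}\log\frac r{|z|}\,\zz\psi\,dm.
\end{equation}
Let $G$ be the operator with kernel
$$G(z,\zeta)=\frac2\pi\log\Big|\frac{1-z\bar\zeta}{z-\zeta}\Big|,$$
so that $\zz(GE)=-E$ and $GE=0$ on $\p\D$. The {\it Green energy} of $f$ is
$$I(f)=\int G(|f'|^2)\,|f'|^2\,dm.$$
For $x\in M$, let $\mathcal H_x$ be the set of holomorphic maps $f:\D\to M$
with $f(0)=x$ and $A(f)+I(f)<\infty$.

\begin{lem}\label{compact}
Let $f_k\in\mathcal H_x$ with $A(f_k)+I(f_k)$ bounded. Then a subsequence
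converges locally uniformly to some $f\in\mathcal H_x$. Along it,
$A(f)\le\liminf A(f_k)$, $I(f)\le\liminf I(f_k)$, and
$N_r(f_k,\beta)\to N_r(f,\beta)$ for all $r\le1$ and all bounded smooth
$\beta$.
\end{lem}
\begin{proof}
On a compact subset of $\D$ we have $G(z,\zeta)\to\infty$ uniformly as
$|z-\zeta|\to0$. So the bound on $I(f_k)$ gives $d>0$, independent of $k$,
such that $\int_{B(z,d)}f_k^*\omega\le\frac16$ for all $z$ in that subset.
By Lemma \ref{grad}, $|f_k'|$ is locally uniformly bounded. By {\bf(A1)} a
subsequence converges locally uniformly, and hence locally smoothly. The
two inequalities follow from Fatou's lemma. The convergence of $N_r$ holds
also for $r=1$, since the areas are bounded and the weight in (\ref{Ndef})
tends to zero at $\p\D$.
\end{proof}

\begin{lem}\label{regular}
Suppose $A(f)<\infty$ and $A(f)-a(r)\le C(1-r)$ for $r$ near $1$. Then
$|f'|\in L^3(\D)$, and $f$ extends continuously to $\overline\D$.
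\end{lem}
\begin{proof}
Lemma \ref{grad}, applied on $B(z,1-|z|)$, gives
$|f'(z)|\le C_1(1-|z|)^{-1/2}$ near $\p\D$. So $f(\D)$ is bounded, and is
relatively compact by {\bf(A1)}. The integral of $|f'|^3$ over
$\{2^{-j-1}\le1-|z|\le2^{-j}\}$ is at most $C_22^{j/2}2^{-j}$. Hence
$f\in W^{1,3}$, and continuity follows from the Sobolev embedding.
\end{proof}

\section{Second variation estimates}

In this section $f:\overline\D\to M$ is continuous and holomorphic in $\D$,
and $|f'|\in L^3(\D)$.

By \cite[Theorem 1.2]{F}, the graph of a continuous map $\overline\D\to M$
which is holomorphic in $\D$ has a neighborhood in $\C\times M$ that is
fiberwise biholomorphic to an open set in a holomorphic vector bundle over
a neighborhood of $\overline\D$. The bundle is trivial over a slightly
larger disc. So we can write
$$f(z)=\Xi(z,w(z)).$$
Here $\Xi$ is a holomorphic map from an open set $W\subset\C\times\C^n$ to
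$M$ with $\p_w\Xi$ invertible, and $w\in W^{1,3}(\D,\C^n)$ is a holomorphic
map whose graph over $\overline\D$ lies in $W$. A {\it variation} of $f$
will mean a family
$$f_\lambda(z)=\Xi(z,w(z)+\lambda\sigma(z)),$$
where $\lambda\in\C$ is small, and $\sigma\in C^\infty(\overline\D,\C^n)$ is
holomorphic in $\D$ with $\sigma(0)=0$. Its {\it field} is the holomorphic
section $s=\p_w\Xi\cdot\sigma$ of $f^*TM$.

The function $\beta(f_\lambda')$ is a polynomial of degree at most two in
$w',\overline{w'}$, with coefficients smooth in $(z,w,\lambda)$. It is
therefore a smooth function of $\lambda$ with values in $L^{3/2}$, and its
$\lambda$-derivatives depend continuously on $w\in W^{1,3}$. The kernel
$G(z,\cdot)$ is bounded in $L^3$, uniformly in $z$. Hence
$f_\lambda\in\mathcal H_{f(0)}$, the quantities $N_r$, $A$, $I$ are smooth in
$\lambda$, and for fixed $\sigma$ they and their derivatives depend
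continuously on $w$.

We approximate $f$ by the discs
$$f^k(z)=\Xi(z,w_k(z)),\qquad w_k(z)=w((1-1/k)z),$$
noting that $w_k\to w$ in $W^{1,3}$ and uniformly. We write $L$ for
$\p_\lambda\p_{\bar\lambda}$ at $\lambda=0$.

\begin{lem}\label{levi}
For every variation of $f$:
\begin{enumerate}
\item[(i)] $LN_r(f_\lambda,\beta)=\av_r\beta(s)$, if $\beta$ is closed and
$0<r\le1$;
\item[(ii)] $LA(f_\lambda)=2\int\zz|s|^2\,dm$;
\item[(iii)] $LI(f_\lambda)\le A(f)\max_{\p\D}|s|^2$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\psi(z,\lambda)$ be the pull-back of a local potential of $\beta$. Then
$\beta(f_\lambda')=\psi_{z\bar z}$, and $\beta(s)=\psi_{\lambda\bar\lambda}$
at $\lambda=0$. So $L\beta(f_\lambda')=\zz\beta(s)$. This gives (ii). It gives
(i) by (\ref{jensen}), first for $r<1$ and then for $r=1$ by continuity.

In (iii) we may replace $f$ by $f^k$, so that everything is smooth up to
the boundary. Let $E=|f_\lambda'|^2$. In the same way, at $\lambda=0$,
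$$E_{\lambda\bar\lambda}=\zz|s|^2,\qquad E_\lambda=\p_z\la s,f'\ra.$$
Put $q=GE_\lambda$. Since $G$ is symmetric,
$$LI=2\int (GE_{\lambda\bar\lambda})\,|f'|^2\,dm+2X,
\qquad X=\int\bar q\,E_\lambda\,dm.$$
The function $GE_{\lambda\bar\lambda}+|s|^2$ is harmonic with boundary values
$|s|^2$. So
$$GE_{\lambda\bar\lambda}\le\max_{\p\D}|s|^2-|s|^2.$$
We have $q=0$ on $\p\D$ and $E_\lambda=-\zz q$. Integrating by parts with each
of the two expressions for $E_\lambda$ gives
$$X=\int|q_{\bar z}|^2\,dm=-\int\overline{q_{\bar z}}\,\la s,f'\ra\,dm.$$
By the Cauchy-Schwarz inequality, $X\le\int|s|^2|f'|^2\,dm$. The two interior
terms cancel, and (iii) follows.
\end{proof}

Next we find fields which are bounded on $\p\D$ and large inside. Fix
$0<\rho<1$ and put
$$Q(f)=N(f,\Ric)-N_\rho(f,\Ric).$$

\begin{lem}\label{frame}
Suppose $f$ is a disc. There is a holomorphic section $\xi$ of $f^*TM$,
smooth on $\overline\D$, with $|\xi|=1$ on $\p\D$ and
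$\log|\xi|^2\le G(|f'|^2)$, such that for every $p(z)=p_1z+p_2z^2$ with
$|p_1|+|p_2|=1$,
\begin{align}
\av_\rho|p\xi|^2&\ge\tfrac14\rho^4\exp(Q(f)/n),\label{gain}\\
2\int\zz|p\xi|^2\,dm&\le4\pi+2nA(f).\label{cost}
\end{align}
\end{lem}
\begin{proof}
Every smooth loop in $GL_n(\C)$ is the product of a unitary loop and the
boundary value of a smooth map $\overline\D\to GL_n(\C)$ which is holomorphic
in $\D$ \cite[Theorem 8.1.1]{PS}. Apply this to the matrix of a holomorphic
frame of $f^*TM$ with respect to a smooth orthonormal frame on $\p\D$. We
get a holomorphic frame $\xi_1,\dots,\xi_n$, smooth on $\overline\D$, which is
orthonormal on $\p\D$. Let $H=(\la\xi_i,\xi_j\ra)$ and $\ell_j=\log|\xi_j|^2$.
The functions $\ell_j$ and $\log\det H$ vanish on $\p\D$, and
$$\zz\log\det H=-\Ric(f'),\qquad m_j:=\zz\ell_j+|f'|^2\ge0.$$
By the maximum principle, $\ell_j\le G(|f'|^2)$.

By (\ref{jensen}), $\av_\rho\log\det H=Q(f)$. By Hadamard's inequality there is
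$j$ with $\av_\rho\ell_j\ge Q(f)/n$. Let $\xi=\xi_j$. We also have
$$\av_\rho\log|p|=\log\big(\rho\max\{|p_1|,\rho|p_2|\}\big)\ge\log(\rho^2/2).$$
So (\ref{gain}) follows from the concavity of the logarithm.

Since $H$ is the identity on $\p\D$, both $\sum_i\ell_i$ and $\log\det H$ have
normal derivative $\tr\p_rH$ there. Hence
$$\sum_i\int m_i\,dm=\int\big(n|f'|^2-\Ric(f')\big)\,dm\le nA(f).$$
Let $\chi$ be the harmonic function with boundary values $|p|^2$, so that
$0\le\chi\le1$. As $\ell_j=0$ on $\p\D$, Green's formula gives
\begin{align*}
\int\zz|p\xi|^2\,dm
&=\frac14\int_{\p\D}\big(\p_r|p|^2+\chi\,\p_r\ell_j\big)\\
&=\int|p'|^2\,dm+\int\chi\,\zz\ell_j\,dm\le2\pi+\int m_j\,dm.
\end{align*}
This proves (\ref{cost}).
\end{proof}

\begin{prop}\label{variation}
Every $f$ as at the beginning of this section has a variation such that:
\begin{enumerate}
\item[\bf(c1)] $\p_\lambda N(f_\lambda,\omega)=0$ at $\lambda=0$;
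\item[\bf(c2)] $|s|^2\le2$ on $\p\D$;
\item[\bf(c3)] $\av_\rho|s|^2\ge\frac18\rho^4\exp(Q(f)/n)$;
\item[\bf(c4)] $LA(f_\lambda)\le13+2nA(f)$.
\end{enumerate}
\end{prop}
\begin{proof}
Apply Lemma \ref{frame} to $f^k$, and write the resulting section as
$\xi^k=\p_w\Xi(z,w_k)\cdot\tau_k$. For variations of $f$, the left side of
{\bf(c1)} is complex linear in $\sigma$. So there is a polynomial $p^k$ as in
the lemma such that $\sigma_k=p^k\tau_k$ satisfies {\bf(c1)}. We show that
$\sigma=\sigma_k$ works for large $k$.

Let $s^k=p^k\xi^k$ be the field of $\sigma_k$ along $f^k$. Its norm differs
from that of the field of $\sigma_k$ along $f$ by a factor which tends to $1$
uniformly. Also $Q(f^k)\to Q(f)$. This gives {\bf(c2)} and {\bf(c3)}.

Let $\mathcal L(\sigma)$ and $\mathcal L_k(\sigma)$ be the values of $LA$ at $f$
and at $f^k$. By (\ref{cost}) and Lemma \ref{levi}(ii),
$$\mathcal L_k(\sigma_k)\le4\pi+2nA(f^k).$$
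Since $|(f^k)'|^2$ is bounded in $L^{3/2}$, the upper bound on $\log|\xi^k|^2$
shows that $\sigma_k$ is bounded in $L^\infty$. Then $\nabla s^k$ is bounded in
$L^2$ by (\ref{bochner}) and (\ref{cost}). Since
$$|\sigma_k'|\le C\big(|\nabla s^k|+(1+|w_k'|)|\sigma_k|\big),$$
$\sigma_k'$ is bounded in $L^2$.

By (\ref{bochner}), $\mathcal L(\sigma)$ is the integral of a Hermitian form in
$(\sigma',\sigma)$. The coefficients of $\sigma'\overline{\sigma'}$,
$\sigma'\bar\sigma$ and $\sigma\bar\sigma$ are polynomials in
$w',\overline{w'}$ of degrees at most $0$, $1$ and $2$, which depend smoothly
on $(z,w)$. So the corresponding coefficients of $\mathcal L_k$ converge to
them in $L^\infty$, $L^2$ and $L^1$ respectively. Hence
$\mathcal L(\sigma_k)-\mathcal L_k(\sigma_k)\to0$. As $4\pi<13$ and
$A(f^k)\to A(f)$, we get {\bf(c4)}.
\end{proof}

\section{A Miyaoka-Mori type inequality}

In this section we prove the main estimate of the article.

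\begin{thm}\label{MMineq}
Let $(M,\omega)$ satisfy {\bf(A1)} and {\bf(A2)}, and let $0<S<S'$ and
$0<\e<1$. If there is no $(S',\e)$-bubble at $x$, then every disc $f$ with
$f(0)=x$ satisfies
$$N(f,\theta_S)\ge-C,$$
where $C$ depends only on $n$, $S$, $S'$ and $\e$.
\end{thm}
\begin{proof}
Put $b=1+nS'$, so that $|\theta_t(v)|\le b|v|^2$ for $0\le t\le S'$. Put
$S_1=(S+S')/2$ and $\mu=1-S/S_1\in(0,1)$. Then
\begin{equation}\label{mu}
\theta_S-\mu\omega=(1-\mu)\theta_{S_1}.
\end{equation}
Let $C_1=6b+2n+19$, and choose $\rho\in(0,1)$ so small that
\begin{equation}\label{rho}
S_1\Big(4n\log\frac1\rho+n\log\frac{8C_1}\mu\Big)\le4nS'\log\frac1\rho.
\end{equation}
Suppose some disc $f_0$ with $f_0(0)=x$ has $N(f_0,\theta_S)<-B$, where $B>0$.
We must bound $B$.

\medskip
{\bf Step 1}: {\it An extremal map.} For $f\in\mathcal H_x$ let
$$\Psi(f)=N(f,\theta_S)-\mu N_\rho(f,\omega)+\kappa N(f,\omega)^2,$$
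where $\kappa>0$ is so small that $\Psi(f_0)<-B$. We have
\begin{equation}\label{below}
\Psi(f)\ge-(b+1)N(f,\omega)+\kappa N(f,\omega)^2,
\end{equation}
so $\inf\Psi$ is finite. Let $\Psi_\delta=\Psi+\delta(A+I)$. Then
$\inf\Psi_\delta\to\inf\Psi$ as $\delta\to0$. Fix $\delta\in(0,1)$ with
$$\inf\Psi_\delta<\min\{-B,\ \inf\Psi+1\}.$$
By Lemma \ref{compact}, $\Psi_\delta$ has a minimizer $f\in\mathcal H_x$. By the
choice of $\delta$ and by (\ref{below}),
\begin{equation}\label{min}
\Psi(f)<-B,\qquad\delta A(f)\le1,\qquad\kappa N(f,\omega)\le b+1.
\end{equation}
From now on $a(r)$ refers to this $f$.

\medskip
{\bf Step 2}: {\it Comparison with smaller discs.} For $0<r<1$ let
$f_r(z)=f(rz)$. Then $A(f_r)=a(r)$ and $N_\tau(f_r,\beta)=N_{r\tau}(f,\beta)$.
Also $I(f_r)\le I(f)$, because the Green function of $\D_r$ is smaller than
that of $\D$. So $\Psi_\delta(f)\le\Psi_\delta(f_r)$ gives
\begin{equation}\label{shrink}
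\begin{split}
N(f,\theta_S)-N_r(f,\theta_S)&+\delta\big(A(f)-a(r)\big)\\
&\le\mu\big(N_\rho(f,\omega)-N_{r\rho}(f,\omega)\big)\\
&\le\mu\big(N(f,\omega)-N_r(f,\omega)\big).
\end{split}
\end{equation}
The last inequality follows from (\ref{Ndef}), since $a$ is non-decreasing.
In particular
$$\delta\big(A(f)-a(r)\big)\le\frac{b+1}\pi A(f)\log\frac1r.$$
By Lemma \ref{regular}, the results of \S3 apply to $f$. Let
$P=N(f,\omega)-N_\rho(f,\omega)$. Taking $r=\rho$ in (\ref{shrink}) and using
(\ref{mu}), we get
\begin{equation}\label{PQ}
P\le S_1Q(f).
\end{equation}

\medskip
{\bf Step 3}: {\it An area bound.} Take the variation of Proposition
\ref{variation}. Since $f$ is a minimizer, $L\Psi_\delta(f_\lambda)\ge0$. By
{\bf(c1)} and Lemma \ref{levi},
$$\mu\av_\rho|s|^2\le\av_1\theta_S(s)+2\kappa N(f,\omega)\av_1|s|^2
+\delta LA+\delta A(f)\max_{\p\D}|s|^2.$$
By (\ref{min}), {\bf(c2)} and {\bf(c4)}, the right side is at most
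$$2b+4(b+1)+(13+2n)+2=C_1.$$
So {\bf(c3)} gives $Q(f)\le4n\log(1/\rho)+n\log(8C_1/\mu)$. Combining this with
(\ref{rho}) and (\ref{PQ}), and using $P\ge\pi^{-1}a(\rho)\log(1/\rho)$, we
obtain
\begin{equation}\label{area}
P\le4nS'\log\frac1\rho,\qquad a(\rho)\le4\pi nS'.
\end{equation}
Moreover, by (\ref{min}) and (\ref{mu}),
\begin{equation}\label{inner}
-B>N(f,\theta_S)-\mu N_\rho(f,\omega)\ge(1-\mu)N_\rho(f,\theta_{S_1})-bP.
\end{equation}

\medskip
{\bf Step 4}: {\it The inner disc.} It remains to bound
$N_\rho(f,\theta_{S_1})$ from below. Let $c(r)=\int_{\D_r}f^*\theta_{S_1}$, so
that $|c(r)|\le b\,a(r)$. Let $r_0$ be the largest number in $(0,\rho]$ with
$a(r_0)\le\frac16$. By Lemma \ref{grad}, $|f'|^2\le\frac43r_0^{-2}$ on
$\D_{r_0/2}$. Hence
$$\int_0^{r_0}a(r)\frac{dr}r\le\frac\pi3+\frac{\log2}6<2.$$

Let $\eta=\e^4/288$. Call $r\in(r_0,\rho/2]$ {\it thin} if
$a(2r)-a(\e r/2)\le\eta$. Suppose $r$ is thin and $\e r\le|z|\le r$. Then Lemma
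\ref{grad}, applied on $B(z,\e r/2)$, gives
$$r|f'(z)|\le\frac{\sqrt{8\eta}}\e=\frac\e6\le\e\,a(r).$$
So the disc $f_r$ satisfies {\bf(b3)}. By (\ref{area}) it satisfies {\bf(b1)}
for $S'$. If $c(r)\le0$, then $\int_{\D_r}f^*\Ric>0$, so
$\int_{\D_r}f^*\theta_{S'}\le0$ and $f_r$ is an $(S',\e)$-bubble at $x$. Therefore
$c(r)>0$ for every thin $r$.

On the other hand,
$$\int_0^{\rho/2}\big(a(2r)-a(\e r/2)\big)\frac{dr}r
=\int_{\e\rho/4}^\rho a(r)\frac{dr}r\le a(\rho)\log\frac4\e .$$
So the radii in $(r_0,\rho]$ which are not thin have measure at most
$\log2+\eta^{-1}a(\rho)\log(4/\e)$ with respect to $dr/r$. Thus
$$\pi N_\rho(f,\theta_{S_1})=\int_0^\rho c(r)\frac{dr}r
\ge-2b-b\,a(\rho)\Big(\log2+\frac{a(\rho)}\eta\log\frac4\e\Big).$$
Together with (\ref{area}) and (\ref{inner}), this bounds $B$ in terms of $n$,
$S$, $S'$ and $\e$.
\end{proof}

\section{A lower estimate of the volume form}

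We now return to (\ref{KRF}), and assume that $\omega_0$ satisfies {\bf(A1)}
and {\bf(A2)}. For $S>0$ define
$$U_S(x)=\inf\{N(f,\theta_S):\ f\text{ is a disc with }f(0)=x\}.$$
Constant discs show that $U_S\le0$.

We use the following case of \cite[Theorem 1.1]{Ma}. Let $\theta$ be the
difference of two smooth closed non-negative $(1,1)$-forms on a connected
complex manifold. Then the infimum of $N(f,\theta)$ over the discs centered
at $x$, as a function of $x$, is either identically $-\infty$ or
$\theta$-plurisubharmonic. The latter means that its sum with any local
potential of $\theta$ is plurisubharmonic. This applies to $U_S$, because
$$\theta_S=(1+nS)\omega_0-S\big(n\omega_0+\Ric(\omega_0)\big).$$

Let $\tr$ be the trace with respect to $\omega(t)$, let $\Delta=\tr\ddb$, and
let $\Box=\p_t-\Delta$. Put
$$F=\log\frac{\omega(t)^n}{\omega_0^n},\qquad
\varphi=\int_0^tF\,d\tau,\qquad v_S=(S-t)F+\varphi+nt.$$
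Then $\omega(t)=\theta_t+\ddb\varphi$. We have $\Box F=-\tr\Ric(\omega_0)$ and
$\Box\varphi=F-n+\tr\theta_t$. Hence for every $S\ge0$,
\begin{equation}\label{vS}
\Box v_S=\tr\theta_S,\qquad v_S(\cdot,0)=0.
\end{equation}

Let $T'<T$. On $M\times[0,T']$ the metrics are uniformly equivalent, and $F$
and $\varphi$ are bounded. By \cite{Sh2} there is a smooth exhaustion function
$\gamma\ge0$ whose Hessian with respect to $\omega_0$ is bounded. So
$|\Delta\gamma|\le C'$ on $M\times[0,T']$ for some $C'$. In particular the
maximum principle holds there for bounded subsolutions.

\begin{lem}\label{envelope}
$v_S(x,t)\ge U_S(x)$ for all $S>0$ and all $(x,t)\in M\times[0,T)$.
\end{lem}
\begin{proof}
We may assume that $U_S$ is $\theta_S$-plurisubharmonic. Fix $T'<T$ and
$\eta>0$, and let
$$V=v_S+\eta\big(\gamma+(C'+1)t\big).$$
By (\ref{vS}), $\Box V\ge\tr\theta_S+\eta$ on $M\times[0,T']$. The function
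$V-U_S$ is lower semicontinuous, is non-negative at $t=0$, and tends to
$+\infty$ at spatial infinity. If it is negative somewhere, it attains a
negative minimum at some $(x_0,t_0)$ with $t_0>0$. At this point
$\p_tV\le0$. Since $U_S-V(\cdot,t_0)$ has a finite maximum at $x_0$, the
sub-mean value inequality gives $\theta_S+\ddb V\ge0$ there. Hence
$\Box V\le\tr\theta_S$ at $(x_0,t_0)$, a contradiction. So $V\ge U_S$, and we
let $\eta\to0$.
\end{proof}

\begin{lem}\label{metric}
$F\le n^2t$ and $\tr\omega_0\le n\exp(v_0)$ on $M\times[0,T)$.
\end{lem}
\begin{proof}
The scalar curvature $R=-\p_tF$ satisfies $\Box R\ge0$, and $R\ge-n^2$ at
$t=0$. This gives the first inequality. By {\bf(A2)} and the parabolic
Schwarz lemma \cite{ST}, $\Box\log\tr\omega_0\le\tr\omega_0$. By (\ref{vS}) with
$S=0$, the function $\log\tr\omega_0-v_0$ is a subsolution. It is bounded on
each $M\times[0,T']$ and equals $\log n$ at $t=0$.
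\end{proof}

\section{A pointwise pseudolocality theorem}

\begin{proof}[Proof of Theorem \ref{t3}]
We may assume $S>\e$. The constants $C_i$ below depend only on $n$, $S$
and $\e$.

(i) Let $S_0=S-\e/2$. Theorem \ref{MMineq}, applied to the pair $S_0<S$,
gives $U_{S_0}(x)\ge-C_1$. By Lemma \ref{envelope},
$$(S_0-t)F+\varphi+nt\ge-C_1$$
at $(x,t)$. By Lemma \ref{metric}, $F$ and $\varphi$ are at most $C_2$. Since
$S_0-t\ge\e/2$, we get $F(x,t)\ge-C_3$. Then $v_0(x,t)\le C_4$, and Lemma
\ref{metric} gives $\omega(t)\ge C_5^{-1}\omega_0$ at $x$. The upper bound
follows from this and $F\le C_2$.

(ii) By \cite{Sh1} there is $t_1=t_1(n)>0$ such that $T>2t_1$ and
$|Rm|\le C(n)$ on $M\times[0,2t_1]$. Moreover $|\nabla^kRm|\le C(n,k)$ at time
$t_1$. So we may assume $t\ge2t_1$. By \cite[Proposition 1.2]{TY} (see also
\cite[Theorem 9]{WY}), there is a holomorphic immersion of a ball in $\C^n$
of radius $r(n,\e)$ into $B_0(x,\e)$, taking the center to $x$, such that the
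pull-back of $\omega(t_1)$ is within a factor $C(n)$ of the Euclidean metric.
By (i), the pull-back of the flow is within a factor $C_6$ of the Euclidean
metric on $[0,t]$. For a K\"ahler-Ricci flow with this property, the interior
estimate \cite[Theorem 1.1]{SW} bounds the curvature at the center at time
$t$ in terms of $n$, $C_6$, the radius, and upper and positive lower bounds
for $t$. Since $2t_1\le t\le S$, this proves (ii).
\end{proof}

We will also need to know how the area of a bubble evolves. Fix $t<T$. By
\cite{Sh1}, $\sqrt\tau|\nabla R|$ is bounded for times $\tau\in(0,t]$. Since
$\p_tF=-R$, it follows that $|d\varphi(\cdot,t)|$ is bounded. By Stokes'
theorem and {\bf(b3)}, every $(S,\e)$-bubble $h$ satisfies
\begin{equation}\label{stokes}
\Big|\int_\D h^*\omega(t)-\int_\D h^*\theta_t\Big|
\le C(t)\,\e\int_\D h^*\omega_0,
\end{equation}
where $C(t)$ depends on the flow but not on $h$, $S$ or $\e$.

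\begin{proof}[Proof of Theorem \ref{t1}]
The statement is invariant under scaling, so we may assume {\bf(A2)}.

Let $S<T$. Then $\omega(S)\ge c\,\omega_0$ for some $c>0$. If there is an
$(S,\e)$-bubble, then (\ref{stokes}) and {\bf(b2)} give $c\le C(S)\e$. So there
is none for small $\e$.

Let $S>T$, and suppose that for some $\e$ there is no $(S,\e)$-bubble.
Decreasing $\e$, we may assume $T\le S-\e$. By Theorem \ref{t3}(ii) the
curvature is bounded on $M\times[0,T)$. This is impossible, since $T<\infty$.
\end{proof}

\begin{rem}
Consider a complete metric on $\C$ with a hyperbolic cusp at infinity and
with area $a$. Its Ricci form has integral $2\pi$. If $S>a/2\pi$, the discs
$z\mapsto rz$ are $(S,\e)$-bubbles for large $r$. So $T\le a/2\pi$. Thus bubbles
cannot be replaced by rational curves in Theorem \ref{t1}, and the
injectivity radius bound cannot be dropped from Corollary \ref{c1}.
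\end{rem}

\section{Rational curves and longtime existence}

We now show that bubbles converge to rational curves when the geometry is
bounded.

\begin{lem}\label{close}
Let $(M,\omega)$ be a complete K\"ahler manifold of bounded geometry. Suppose
$(M,\omega,x_k)$ converges smoothly, with its complex structure, to
$(M',\omega',x')$. Let $h_k$ be non-constant discs whose areas $a_k$ are
bounded. Assume that $d(h_k(0),x_k)\to0$, and that $|h_k'|\le\e_ka_k$ on
$\{\e_k\le|z|\le1\}$, where $\e_k\to0$. Then there are rational curves
$u_1,\dots,u_m$ in $M'$, one of which passes through $x'$, such that along a
subsequence
$$\int_\D h_k^*\beta\to\sum_j\int u_j^*\beta'$$
whenever $\beta$ is a closed $2$-form on $M$ which converges to $\beta'$ under
the convergence of the manifolds.
\end{lem}
\begin{proof}
By the monotonicity formula there are $r_1,c>0$ such that $h_k$ has area at
least $c$ in every ball of radius $r_1$ which is centered on its image and
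misses $h_k(\p\D)$. The lengths of the curves $h_k(\p\D)$ tend to zero. So the
images of the $h_k$ have bounded diameter. We may therefore regard the $h_k$
as $J_k$-holomorphic maps into a compact subset of $M'$, where $J_k$ converges
smoothly to the complex structure of $M'$. Their areas are bounded, and a
subsequence converges to a constant in $C^1_{loc}(\overline\D\setminus\{0\})$.

By Gromov's compactness theorem (\cite{IS}; see also \cite[\S4.7,
\S5.3]{MS}), a further subsequence converges to this constant together with
a finite tree of rational curves $u_1,\dots,u_m$ attached to it. No area is
lost, the integrals converge as stated, and the images converge in the
Hausdorff distance. If $m\ge1$, then $x'=\lim h_k(0)$ lies on some $u_j$. If
$m=0$, the images shrink to a point. They then lie in small balls on which
$\omega$ has a uniformly bounded primitive, and Stokes' theorem gives
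$a_k\le C\e_ka_k$. This is impossible for large $k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
After scaling we may assume {\bf(A2)}.

(i) Pass to a subsequence converging to the given limit. Apply Theorem
\ref{t3}(ii) with $\e=1/j$ and $S=T+1/j$, for $j\ge2$. For each $j$ and all
large $k$, there is a $(T+1/j,1/j)$-bubble at a point of $B_0(x_k,1/j)$. So
along a further subsequence we have $(T+\e_k,\e_k)$-bubbles $h_k$ with
$\e_k\to0$ and $d(h_k(0),x_k)\to0$. We may assume
$$\int_\D h_k^*\omega_0\to a,\qquad\int_\D h_k^*\Ric(\omega_0)\to c.$$
By {\bf(b1)} and {\bf(b2)}, $a\le4\pi nT$ and $a\le Tc$.

The metric $\omega(T/2)$ is uniformly equivalent to $\omega_0$, and it has
bounded geometry by \cite{CGT}. So Lemma \ref{close} applies to it, after
$\e_k$ is multiplied by a constant. Let $u_1,\dots,u_m$ be the resulting
curves. By (\ref{stokes}), for each $0<t<T$,
$$\sum_j\int u_j^*\omega'(t)=a-tc.$$
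Every term on the left is positive, and $a-Tc\le0$. Hence $a=Tc$, and every
$u_j$ is vanishing. The area of $u_j$ is an affine function of $t$ with slope
$-2\pi\,c_1(M')\cdot u_j$. So $c_1(M')\cdot u_j\ge1$ for each $j$, and
$$\sum_jc_1(M')\cdot u_j=\frac c{2\pi}=\frac a{2\pi T}\le2n.$$

(ii) If $x\in\Sigma$, we can take $x_k\to x$ in (i), and then $M'=M$ and
$x'=x$. If $x\notin\Sigma$, then $\omega(t)$ is bounded below by a fixed positive
multiple of $\omega_0$ near $x$, for all $t<T$. So the area of any compact
curve through $x$ stays away from zero.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c1}]
Suppose $T<\infty$. Then the curvature is unbounded, so Theorem \ref{t2}(i)
gives a vanishing curve $u$ in some limit. Let $q=c_1(M')\cdot u$. Then
$1\le q\le2n$ and $\int u^*\omega'(t)=2\pi q(T-t)$. Composing $u$ with the
embeddings which define the convergence gives smooth maps $u_k:S^2\to M$.
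Since the Ricci forms at time $T/2$ converge, $c_1(M)\cdot u_k=q$ for large
$k$. Then
$$\int u_k^*\omega_0=\int u_k^*\omega(T/2)+\pi qT\to2\pi qT>0.$$
So neither $c_1(M)$ nor $[\omega_0]$ vanishes on $\pi_2(M)$. If
$[\omega_0/2\pi]$ is integral, it also follows that $qT$ is an integer.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c2}]
Every rational curve has positive area for $t<T$, so $T$ is at most the
infimum. Suppose $T<\infty$. Under the present assumptions,
\cite[Theorem 1.1]{CTY} states that the curvature is bounded on
$(M\setminus K)\times[0,T)$ for some compact set $K$. So $\Sigma$ is compact and
non-empty. By Theorem \ref{t2} there is a vanishing rational curve in $M$,
and it realizes the value $T$.

Let $\mathcal C$ be the set of compact effective $1$-cycles $Z$ in $M$ with
$\int_Z\theta_T=0$ and $\int_Z\omega_0\le4\pi nT$. Integrals of closed forms are
locally constant on the cycle space of $M$ \cite{BM}, so $\mathcal C$ is a
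union of connected components of this complex space. The area of each
irreducible component of such a cycle tends to zero as $t\to T$. So the cycle
lies in $\Sigma$, by the proof of Theorem \ref{t2}(ii). By Bishop's theorem
$\mathcal C$ is compact. By Theorem \ref{t2}(i) its cycles cover $\Sigma$. Hence
$\Sigma$ is the image of the compact analytic set
$\{(Z,x)\in\mathcal C\times M:x\in Z\}$, and it is analytic by Remmert's proper
mapping theorem.
\end{proof}

\begin{rem}\label{rCTY}
In Corollary \ref{c2}, suppose the bisectional curvature of $\omega_0$ is
non-negative and $T<\infty$. Let $u$ be a vanishing rational curve. Then
$u^*TM$ is a sum of line bundles of non-negative degree. So the deformations
of $u$ are unobstructed and fill an open set, and they are all vanishing.
Thus the compact analytic set $\Sigma$ has an interior point, which is
impossible because $M$ is connected and non-compact. This recovers
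\cite[Theorem 1.2]{CTY}.
\end{rem}

\begin{rem}
We do not know whether the formula of Corollary \ref{c2}, which uses only
the curves in $M$ itself, holds for all metrics of bounded geometry.
\end{rem}

We finish with a consequence which does not involve the flow. It is a
non-compact form of the uniruledness criterion of \cite{MM,BDPP,Ou}.

\begin{cor}
Let $(M,\omega_0)$ be a connected complete K\"ahler manifold of bounded
geometry, let $x\in M$, and let $S>0$. Then either a rational curve of area
at most $4\pi nS$ passes through $x$, or there is a
$\theta_S$-plurisubharmonic function $U\le0$ on $M$ with $U(x)>-\infty$.
\end{cor}
\begin{proof}
We may assume {\bf(A2)}. If $U_S(x)>-\infty$, take $U=U_S$. Otherwise Theorem
\ref{MMineq} gives an $(S+1/k,1/k)$-bubble at $x$ for every $k\ge2$. Apply
Lemma \ref{close} with $x_k=x$ and $\beta=\omega_0$.
\end{proof}

\end{document}
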